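\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bC}{\mathbf C}
\newcommand{\bR}{\mathbf R}

\begin{document}

\title{\bf The radius of the Banach-Mazur compactum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every $n$-dimensional real normed space $X$ there is an $n$-dimensional real normed space $Y$ with
\[ d(X,Y)\ge \bigl(1-C(\log n)^{-1/20}\bigr)\sqrt n, \]
where $d$ is the Banach-Mazur distance and $C$ is an absolute constant. Hence the radius of the Banach-Mazur compactum is $(1-o(1))\sqrt n$, which answers a question of Lassak and Szarek in the negative. A single space $Y$ can be chosen for $\exp(n^{3/2})$ given spaces $X$.
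\end{abstract}

\section{Introduction}

The Banach-Mazur distance between two $n$-dimensional real normed spaces $X$ and $Y$ is the minimum $d(X,Y)$ of $\|T\|\,\|T^{-1}\|$ over all isomorphisms $T:Y\to X$. John \cite{John} proved the following in 1948.
\begin{quote}{\sl Every $n$-dimensional normed space $Y$ satisfies $d(\ell_2^n,Y)\le\sqrt n$.}\end{quote}
Equality holds for $Y=\ell_\infty^n$. It is natural to ask whether another center does better than $\ell_2^n$, that is, to ask for the radius
\begin{equation}\mathcal R_n=\min_X\max_Y d(X,Y)\end{equation}
of the Banach-Mazur compactum. In the plane there is a better center: Stromquist \cite{Stromquist} showed that $\mathcal R_2=\sqrt{3/2}$. In high dimensions, Gluskin \cite{Gluskin} constructed pairs of spaces at distance at least $cn$, so the triangle inequality gives
\begin{equation}\label{eq:known}\sqrt{cn}\le\mathcal R_n\le\sqrt n\end{equation}
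with a small absolute constant $c>0$. Bourgain and Szarek \cite{BS} found spaces far from Euclidean around which the compactum still has radius $O(\sqrt n)$. The recent survey of Lassak and Szarek records \eqref{eq:known} and raises the next question \cite[Section 3.2]{LS}.

\begin{question}[Lassak and Szarek]\label{q:LS}
Is there an absolute constant $\theta\in(0,1)$ such that $\mathcal R_n\le\theta\sqrt n$ for all $n\ge3$?
\end{question}

We show that the answer is negative. The Euclidean space is an asymptotically optimal center, with the exact constant.

\begin{theorem}\label{th:radius}
There is an absolute constant $C>0$ such that, for every $n\ge2$,
\begin{equation}\bigl(1-C(\log n)^{-1/20}\bigr)\sqrt n\le\mathcal R_n\le\sqrt n.\end{equation}
\end{theorem}

The lower bound persists if many centers are allowed. Theorem \ref{th:radius} follows from John's theorem and the case of one space in the next statement.

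\begin{theorem}\label{th:main}
Let $n\ge 2$ and let $\mathcal X$ be a family of at most $\exp(n^{3/2})$ real normed spaces of dimension $n$. There is an $n$-dimensional real normed space $Y$ such that
\begin{equation}d(X,Y)\ge\bigl(1-C(\log n)^{-1/20}\bigr)\sqrt n\end{equation}
for all $X\in\mathcal X$, where $C>0$ is an absolute constant.
\end{theorem}

Section 2 contains the background. In Section 3 we construct a random space $Y$, whose main extreme points and facet normals are close to sign vectors on the lines of a finite affine plane. Vectors on such lines have been used to build mutually unbiased bases \cite{WB} and equiangular frames \cite{FMT}. The use of random spaces goes back to Gluskin. His argument runs over a net of at least $e^{cn^2}$ operators, whereas our sign vectors depend on only $n^{3/2+o(1)}$ random bits.

In Section 4 we replace the net by conditioning. We regard a hypothetical good isomorphism as a random matrix, and reveal information about it until its first two moments stabilize. The potential used for this is the von Neumann entropy, as in the learning of quantum states \cite{ACHKN}.

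In Section 5 we show that the part of the matrix which remains unknown sends our sign vectors to almost Gaussian vectors. This uses Lindeberg's replacement method and two levels of conditioning, chosen as in the strong regularity lemma \cite{AFKS,Tao}. For conditional central limit theorems of a related kind, see \cite{Reeves}. In Section 6 we couple two copies of the construction and complete the proof.

\section{Notation and background}

We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|_{\op}$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert-Schmidt and trace norms of a matrix. The centered Gaussian measure with covariance $\Gamma$ is $\gamma_\Gamma$, and $g,g'$ always have law $\gamma_{I/n}$ on $\R^n$. Relative entropy, mutual information and the quadratic Wasserstein distance are denoted by $D(\cdot\|\cdot)$, $\mathrm I(\cdot\,;\cdot)$ and $W_2$. The letters $c,C$ stand for positive absolute constants, not necessarily the same at each occurrence. We may and do assume that $n$ is large, and we put $L=\log n$.

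We use the following known facts.
\begin{enumerate}
\item {\sl Entropy} (see \cite{CT}). One has $\E D(\Law(\omega|Z)\|P)=D(\Law(\omega)\|P)+\mathrm I(\omega;Z)$. Relative entropy is convex, and with respect to a product measure it is at least the sum of the relative entropies of the marginals. If $\zeta$ has law $\gamma_{sI}$ and is independent of $(\omega,Z,U)$, then
\begin{equation}\label{eq:channel}\mathrm I(\omega;U+\zeta\,|\,Z)\le\frac{\E|U|^2}{2s}.\end{equation}

\item {\sl The inequalities of Marton} \cite{Marton} {\sl and Talagrand} \cite{Talagrand}. A probability measure $\mu$ on $\{-1,1\}^q$ can be coupled with the uniform measure $\nu$ so that the expected proportion of differing coordinates is at most $\sqrt{D(\mu\|\nu)/(2q)}$. For a probability measure $\mu$ on $\R^n$,
\begin{equation}\label{eq:T2}W_2^2(\mu,\gamma_\Gamma)\le2\|\Gamma\|_{\op}\,D(\mu\|\gamma_\Gamma).\end{equation}

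\item {\sl Gaussian couplings} (see \cite{BJL}). For positive semidefinite $\Gamma,\Gamma^*$, the maximum of $\E\langle G,G^*\rangle$ over the couplings of $\gamma_\Gamma$ and $\gamma_{\Gamma^*}$ equals
\begin{equation}\label{eq:F}F(\Gamma,\Gamma^*):=\|\Gamma^{1/2}(\Gamma^*)^{1/2}\|_1=\inf_{M\succ0}\tfrac12\bigl(\tr M\Gamma+\tr M^{-1}\Gamma^*\bigr).\end{equation}
If both matrices are invertible, the infimum is attained, and the two traces are then equal. Here and below a star on a vector or matrix is only a label. The transpose is written $A^{\top}$.

\item {\sl Random matrices.} If $m\le cr$, the singular values of an $r\times m$ matrix of independent random signs lie in $[\sqrt r/2,2\sqrt r]$ with probability at least $1-2e^{-cr}$ \cite[Theorem 5.39]{Vershynin}. If $Y_i$ are independent positive semidefinite $N\times N$ matrices with $\|Y_i\|_{\op}\le a$ and $\|\sum\E Y_i\|_{\op}\le\mu$, then (see \cite{Tropp})
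\begin{equation}\label{eq:chernoff}\mathbb P\Bigl(\Bigl\|\sum Y_i\Bigr\|_{\op}\ge3\mu\Bigr)\le Ne^{-\mu/a}.\end{equation}

\item {\sl Trace inequalities} (see \cite{Carlen}). Klein's inequality is $\tr A(\log A-\log B)\ge\tr A-\tr B$ for $A\succeq0$ and $B\succ0$. The Golden-Thompson inequality is $\tr e^{H+H'}\le\tr(e^He^{H'})$ for symmetric $H,H'$.
\end{enumerate}

Let $\mathcal F$ be the class of convex functions on $\R^n$ with $1$-Lipschitz gradient. These functions suffice to test closeness in $W_2$.

\begin{lemma}\label{lem:test}
Let $Z$ take finitely many values, and let $U,G$ be square integrable random vectors in $\R^n$. Assume that $|\E\varphi(U)-\E\varphi(G)|\le\eta$ for every $\varphi\in\mathcal F$, where $\varphi$ may depend on $Z$. Then
\begin{equation}\E W_2^2\bigl(\Law(U|Z),\Law(G|Z)\bigr)\le2\eta+3\sqrt{\eta\,\E|G|^2}.\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa$ be the maximum of $\E\langle U,G\rangle$ over the couplings of the conditional laws. By Kantorovich duality \cite[Chapter 2]{Villani}, $\kappa$ is the infimum of $\E\psi(U)+\E\widehat\psi(G)$ over closed proper convex functions $\psi$ depending on $Z$, where $\widehat\psi$ is the Legendre transform.

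For $t>0$ put $\psi_t(x)=\inf_v\{\psi(v)+|x-v|^2/(2t)\}$. Then $\psi_t\le\psi$ and $t\psi_t\in\mathcal F$. The Legendre transform of $\psi_t$ is $\widehat\psi+t|\cdot|^2/2$, so $\psi_t(x)+\widehat\psi(x)\ge(1-t/2)|x|^2$. It follows that $\kappa\ge(1-t/2)\E|G|^2-\eta/t$.

The hypothesis for $\varphi=|\cdot|^2/2$ gives $\E|U|^2\le\E|G|^2+2\eta$. Hence
\[\E|U|^2+\E|G|^2-2\kappa\le2\eta+t\,\E|G|^2+2\eta/t,\]
and we optimize in $t$.
\end{proof}

\section{A random space built on an affine plane}

Let $q$ be the largest prime with $q\le\sqrt n$, and let $N=q^2$. By the prime number theorem with its classical error term, $q\ge(1-C/L)\sqrt n$. Set
\begin{equation}h=\lceil e^{(\log L)^2}\rceil,\qquad J=\lfloor\sqrt L\rfloor,\qquad r_j=h^{9j}\ \ (0\le j\le J),\qquad m_j=r_j/h\ \ (1\le j\le J).\end{equation}
Thus $h$ grows faster than any power of $L$, while $r_J=n^{o(1)}$. We call a quantity {\it negligible} if its absolute value is at most $L^Ch^{-c}$.

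Identify the first $N$ coordinates of $\R^n$ with the points of the affine plane $\mathbb F_q^2$. Its lines form $q+1$ parallel classes of $q$ lines each, and two distinct points lie on exactly one line. Fix disjoint families of lines $\mathcal L_1,\dots,\mathcal L_J$, each consisting of $\lfloor q/J\rfloor$ parallel classes. Partition each line of $\mathcal L_j$ into {\it segments} of cardinality between $r_j$ and $2r_j$.

To each segment $b$ of a line in $\mathcal L_j$ attach vectors $u_{b,a}$ and $u^*_{b,a}$, $1\le a\le m_j$, which have entries $\pm q^{-1/2}$ on $b$ and vanish elsewhere. Let $\omega$ be the list of all these vectors, and let $P$ be the uniform measure on the set of all such lists. Write $\Pi_b$ for the orthogonal projection onto the span of $u_{b,1},\dots,u_{b,m_j}$.

Given $\omega$ and $\ell\in\mathcal L_j$, choose for each segment $b$ of $\ell$ a sign $\varepsilon_b$ and an index $a_b\le m_j$, independently and uniformly, and put
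\begin{equation}\label{eq:yz}
y=\sum_b\varepsilon_bu_{b,a_b},\qquad z=\sum_b\varepsilon_bu^*_{b,a_b},\qquad z^\circ=\sum_b\varepsilon_b(I-\Pi_b)u^*_{b,a_b}.
\end{equation}
Let $A_\ell$, $A_\ell^*$ and $A_\ell^\circ$ be the covariance matrices of $y$, $z$ and $z-z^\circ$ for fixed $\omega$ and $\ell$. For example, $A_\ell=\frac1{m_j}\sum_{b,a}u_{b,a}u_{b,a}^{\top}$, and its diagonal entries on $\ell$ equal $1/q$.

We also need two finite sets $\Xi,\Xi^*\subset\R^n$ that do not depend on $\omega$. A vector $w$ is called {\it tame} if $|\langle w,\xi\rangle|\le L/q$ for all $\xi\in\Xi\cup\Xi^*$. We regard the spaces in $\mathcal X$ and their duals as norms on $\R^n$.

\begin{lemma}\label{lem:good}
One can choose $\Xi$, $\Xi^*$ and a set $\Omega_0$ with $P(\Omega_0)\ge1/2$ so that the following hold for all $\omega\in\Omega_0$, $1\le j\le J$ and $\ell\in\mathcal L_j$.
\begin{enumerate}
\item[\rm(i)] $(\E\|Tg\|_X^2)^{1/2}\le4\max_{\xi\in\Xi}\|T\xi\|_X$ for every $X\in\mathcal X$ and every $n\times n$ matrix $T$. The same holds with $X^*$ and $\Xi^*$. Also, $|\langle\xi,\xi^*\rangle|\le L/q$ for $\xi\in\Xi$ and $\xi^*\in\Xi^*$.
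\item[\rm(ii)] $\|A_\ell\|_{\op},\|A^*_\ell\|_{\op}\le8h/q$, and all coordinates of $z^\circ$ are at most $(1+h^{-1/4})q^{-1/2}$ in absolute value.
\item[\rm(iii)] The averages of $A_\ell$, $A_\ell^*$ and $hA^\circ_\ell$ over $\ell\in\mathcal L_j$ have operator norm at most $3/N$.
\item[\rm(iv)] Each of $y$ and $z^\circ$ is tame with probability at least $1-n^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Xi$ and $\Xi^*$ each consist of $n^3$ independent copies of $g$, and let $\omega$ have law $P$. By Fubini's theorem it suffices to show that each assertion holds with probability $1-o(1)$.

(i) The expression $(\E\|Tg\|_X^2)^{1/2}$ is a norm on matrices, and on its unit sphere $\|Tx\|_X\le\sqrt n|x|$. Take a $1/n$-net of this sphere with at most $(3n)^{n^2}$ elements. For each of them $\mathbb P(\|Tg\|_X\ge1/2)\ge c$, by the Paley-Zygmund inequality and the equivalence of Gaussian moments. So, outside an event of probability at most $e^{n^{3/2}}(3n)^{n^2}e^{-cn^3}$, every element of every one of the nets satisfies $\max_\Xi\|T\xi\|_X\ge1/2$. With probability $1-o(1)$ all $\xi$ satisfy $|\xi|\le2$, and the first claim follows by approximation. The dual claim is proved in the same way, and the last one follows from the Gaussian tail bound.

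(ii) The singular value estimate holds for all segments simultaneously with probability $1-o(1)$. It gives the bounds on $A_\ell$ and $A_\ell^*$, and also $|\Pi_be_i|^2\le4m_j/r_j=4/h$. By Hoeffding's inequality, a given coordinate of $\Pi_bu^*_{b,a}$ then exceeds $h^{-1/4}q^{-1/2}$ in absolute value with probability at most $2e^{-\sqrt h/8}$. We take a union bound.

(iii) The sums of $A_\ell$ over the different parallel classes are independent. Each has mean $I/q$ on $\R^N$ and norm at most $2r_j/q$. There are $n^{1/2-o(1)}$ classes and $r_j=n^{o(1)}$, so \eqref{eq:chernoff} applies. The same is true for $A^*_\ell$. For $A_\ell^\circ$ the mean is at most $I/(hq)$, because by symmetry $\E\Pi_b$ is a multiple of the identity of $\R^b$, with trace at most $m_j$.

(iv) A fixed vector of length at most $1$ fails to be tame with probability at most $4n^3e^{-L^2/2}$. Apply Markov's inequality and a union bound over the lines.
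\end{proof}

For $\omega\in\Omega_0$, let $K_\omega$ be the absolutely convex hull of $L^{-1}\Xi$ and of all tame values of $y$, on all lines of $\mathcal L_1\cup\dots\cup\mathcal L_J$. By (i), $\Xi$ spans $\R^n$, so $K_\omega$ is the unit ball of a normed space $Y_\omega$.

Put $\mu=(1+h^{-1/4})/q$. Values of $y$ and $z^\circ$ on the same line are orthogonal. On different lines their supports have at most one common point, so $|\langle y,z^\circ\rangle|\le\mu$. Therefore
\begin{equation}\label{eq:polar}\sup_{x\in K_\omega}\langle x,w\rangle\le\mu\quad\text{if $w$ is a tame value of $z^\circ$, or if }w\in L^{-1}\Xi^*.\end{equation}

From now on we assume that $0<\theta\le1$ and that
\begin{equation}\label{eq:assume}\text{for every $\omega\in\Omega_0$ there is $X\in\mathcal X$ with }d(X,Y_\omega)\le\theta/\mu.\end{equation}
Since $1/\mu\ge(1-C/L)\sqrt n$, Theorem \ref{th:main} will follow once we show that $\theta\ge1-CL^{-1/20}$.

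One space $X$ works for all $\omega$ in a set $\Omega_1\subset\Omega_0$ with $P(\Omega_1)\ge\frac12e^{-n^{3/2}}$. For $\omega\in\Omega_1$ choose $T_\omega$ with $T_\omega K_\omega\subset B_X\subset(\theta/\mu)T_\omega K_\omega$, where $B_X$ is the unit ball of $X$. Define $S_\omega$ by
\begin{equation}\label{eq:T1}S_\omega^{\top}T_\omega=I.\end{equation}
Then $\|S_\omega w\|_{X^*}\le\theta$ for the vectors $w$ in \eqref{eq:polar}. So, for all $\omega,\omega'\in\Omega_1$,
\begin{equation}\label{eq:sep}\langle T_\omega y,S_{\omega'}z^\circ\rangle\le\theta\end{equation}
whenever $y$ is a tame value for $\omega$ and $z^\circ$ is a tame value for $\omega'$. Moreover, (i) and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq:ell}\E\langle T_\omega g,S_{\omega'}g'\rangle\le16L^2\end{equation}
for any joint law of $(\omega,g,\omega',g')$ in which $g$ is independent of $\omega$ and $g'$ is independent of $\omega'$. Fixing $\omega,\omega'$ and taking for $g'$ a suitable orthogonal image of $g$, we get
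\begin{equation}\label{eq:apriori}\|S_{\omega'}^{\top}T_\omega\|_1\le16nL^2.\end{equation}

Only \eqref{eq:T1}--\eqref{eq:apriori} will be used. They are preserved by a {\it change of position}, that is, by replacing every pair $(T_\omega,S_\omega)$ with $(M^{1/2}T_\omega,M^{-1/2}S_\omega)$ for one matrix $M\succ0$.

\section{Conditioning and the choice of a position}

In the next lemma $\omega$ is a random variable with finitely many values. The other random variables may be defined on extensions of the probability space.

\begin{lemma}\label{lem:stable}
Let $V=V(\omega)$ be a random vector in a Euclidean space of dimension at most $n^3$, with $|V|\le n^4$ and $v:=\E|V|^2\ge1$. Let $Z_*$ take finitely many values, and let $B>0$ and $1/n\le\tau\le1$. There is a random variable $Z$ with finitely many values, which determines $Z_*$, such that
\begin{equation}\label{eq:cost}\mathrm I(\omega;Z)\le\mathrm I(\omega;Z_*)+CB\tau^{-2}L\end{equation}
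and the following hold, where $\bR=V-\E[V|Z]$ and $\bC=\E[\bR\bR^{\top}|Z]$.
\begin{enumerate}
\item[\rm(a)] For every random variable $W$ with $\mathrm I(\omega;W|Z)\le B$,
\begin{align*}
\E\bigl|\E[\bR|Z,W]\bigr|^2&\le\tau^2v,\\
\E\bigl\|\E[VV^{\top}|Z,W]-\E[VV^{\top}|Z]\bigr\|_1&\le2\tau v,\\
\E\bigl\|\E[\bR\bR^{\top}|Z,W]-\bC\bigr\|_1&\le4\tau v.
\end{align*}
\item[\rm(b)] $\bC=\bC_0+\bC_1$, where $\bC_0,\bC_1\succeq0$ are functions of $Z$ with $\E\tr\bC_0\le2\tau^2v$ and $\|\bC_1\|_{\op}\le8vL/B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $M_Z=\E[VV^{\top}|Z]$ and
\[\Phi(Z)=\E\tr(M_Z\log M_Z)+\E\bigl|\E[V|Z]\bigr|^2.\]
By convexity, both terms are nondecreasing when $Z$ is refined. Also $|\Phi(Z)|\le CvL$.

Start with $Z=Z_*$. Suppose that some $W$ with $\mathrm I(\omega;W|Z)\le B$ satisfies $\Phi(Z,W)>\Phi(Z)+\tau^2v$. By discretizing the conditional law of $\omega$ given $(Z,W)$, we may assume that $W$ takes finitely many values. We then replace $Z$ by $(Z,W)$. The process stops after at most $C\tau^{-2}L$ steps, which gives \eqref{eq:cost}.

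At the end, no $W$ as in (a) increases either term of $\Phi$ by more than $\tau^2v$. For the second term this is the first inequality in (a). Next write $M=M_Z$ and $M'=M_{Z,W}$, and work on the range of $M$, which contains that of $M'$. Let $H=\tau\operatorname{sgn}(M'-M)$. Klein's inequality for $M'$ and $e^{\log M+H}$, the Golden-Thompson inequality and the bound $e^H\preceq I+H+\tau^2I$ give
\[\tr M'(\log M'-\log M)\ge\tr M'-\tr M+\tau\|M'-M\|_1-\tau^2\tr M.\]
The mean of the left side is the increase of the first term of $\Phi$. Hence $\E\|M'-M\|_1\le2\tau v$.

With $\Delta=\E[\bR|Z,W]$ and $\bar V=\E[V|Z]$, the matrix in the third inequality equals $M'-M-\Delta\bar V^{\top}-\bar V\Delta^{\top}$. So that inequality follows from the first two.

For (b), let $\bC_0$ be the spectral part of $\bC$ above $8vL/B$. Its expected rank is at most $B/(8L)$. Let $W$ list the coordinates of $V$ along the corresponding eigenvectors, rounded to multiples of $n^{-3}$. Each coordinate takes at most $n^8$ values, so $\mathrm I(\omega;W|Z)\le B$. Given $(Z,W)$, these coordinates have total variance at most $n^{-3}$. Thus (a) gives $\E\tr\bC_0\le\tau^2v+n^{-3}\le2\tau^2v$.
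\end{proof}

As a first application we find a position in which $T$ and $S$ have moderate size.

\begin{proposition}\label{prop:position}
There is a probability measure $\rho$ on $\Omega_1$ with $D(\rho\|P)\le2n^{3/2}$ such that, after a change of position,
\begin{equation}\label{eq:position}\E_\rho\bigl(\|T\|_2^2+\|S\|_2^2\bigr)\le CnL^2,\qquad \max_{\Omega_1}\bigl(\|T\|_2+\|S\|_2\bigr)\le n^4.\end{equation}
\end{proposition}

\begin{proof}
For a probability measure $\rho$ on $\Omega_1$ let
\[F(\rho)=F\bigl(\tfrac1n\E_\rho TT^{\top},\tfrac1n\E_\rho SS^{\top}\bigr).\]
By \eqref{eq:F} and \eqref{eq:T1}, $F(\rho)\ge1$. Taking $M=S_{\omega'}S_{\omega'}^{\top}$ in \eqref{eq:F} and using \eqref{eq:apriori}, we get $F(\rho)\le256nL^4$. Choose $\rho$ minimizing
\[D(\rho\|P)+nL^5\log F(\rho).\]
Comparison with the uniform measure on $\Omega_1$ shows that $D(\rho\|P)\le2n^{3/2}$.

Write $F=F(\rho)$, let $\omega$ have law $\rho$, and change the position so that $\E\|T\|_2^2=\E\|S\|_2^2=nF$. Some $\omega'$ has $\|T_{\omega'}\|_2^2\le nF$, and $T_\omega=T_{\omega'}(S_{\omega'}^{\top}T_\omega)$. Hence $\|T_\omega\|_2\le256n^2L^4$ for all $\omega\in\Omega_1$, and similarly for $S_\omega$. It remains to prove that $F\le CL^2$.

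Apply Lemma \ref{lem:stable} to $V=(T,S)$ with $Z_*$ constant, $B=nL$ and $\tau=1/L$. Then $\mathrm I(\omega;Z)\le nL^5$. Let $\Gamma=\frac1n\E[TT^{\top}|Z]$. Given $(\omega,Z)$, let $g$, $G$ and $\zeta$ be independent, with $G\sim\gamma_\Gamma$ and $\zeta\sim\gamma_{FI/(nL)}$. For $\varphi\in\mathcal F$ depending on $Z$, Gaussian interpolation gives
\[\E\varphi(Tg+\zeta)-\E\varphi(G+\zeta)=\frac12\int_0^1\E\tr\Bigl[\nabla^2\varphi(U_t)\bigl(\tfrac1nTT^{\top}-\Gamma\bigr)\Bigr]dt,\]
where $U_t=\sqrt t\,Tg+\sqrt{1-t}\,G+\zeta$. By \eqref{eq:channel}, $\mathrm I(\omega;U_t|Z)\le nL$. So, by Lemma \ref{lem:stable}(a), the right side is at most $2F/L$ in absolute value. Removing $\zeta$ changes each expectation on the left by at most $F/(2L)$. Lemma \ref{lem:test} now gives
\[\E W_2^2\bigl(\Law(Tg|Z),\gamma_\Gamma\bigr)\le CFL^{-1/2}.\]
The same holds for $Sg$ and $\Gamma^*=\frac1n\E[SS^{\top}|Z]$.

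Given $Z$, glue these two couplings to an optimal coupling of $\gamma_\Gamma$ and $\gamma_{\Gamma^*}$. From \eqref{eq:ell} we obtain
\[\E F\bigl(\Law(\omega|Z)\bigr)\le16L^2+CFL^{-1/4}.\]
On the other hand, the minimality of $\rho$ and Jensen's inequality give
\[nL^5\log F\le\mathrm I(\omega;Z)+nL^5\log\E F\bigl(\Law(\omega|Z)\bigr).\]
Thus $F/e\le16L^2+CFL^{-1/4}$, and $F\le CL^2$.
\end{proof}

\section{Gaussian approximation along the lines}

From now on $\omega$ has law $\rho$ and \eqref{eq:position} holds. We keep only the first $N$ columns of $T$ and $S$, and regard $V=(T,S)$ as a vector in $\R^{2n}\otimes\R^N$.

Apply Lemma \ref{lem:stable} successively for $j=0,1,\dots,J$, with $\tau=h^{-2}$ and $B=q^3h^3r_j$. We obtain random variables $Z_0,\dots,Z_J$, each of which determines the previous ones, such that
\begin{equation}\label{eq:info}\E D\bigl(\Law(\omega|Z_j)\|P\bigr)\le q^3h^7r_jL^2.\end{equation}

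We first choose one of these levels. Let $\Gamma_j$ and $\Gamma_j^*$ be the averages of the conditional covariance matrices, given $Z_j$, of the $N$ columns of $T$ and of $S$. Let $M_j=M_j(Z_j)$ minimize
\[\tfrac12\bigl(\tr M\Gamma_j+\tr M^{-1}\Gamma_j^*\bigr)\quad\text{subject to}\quad L^{-3}I\preceq M\preceq L^3I,\]
and let $f_j$ be one plus the expected minimum. For any $M\succ0$, the matrix $M'=(M+L^{-3}I)(I+L^{-3}M)^{-1}$ is admissible, and $M'\preceq M+L^{-3}I$, $(M')^{-1}\preceq M^{-1}+L^{-3}I$. Hence, by \eqref{eq:F} and \eqref{eq:position},
\begin{equation}\label{eq:fid}\E F(\Gamma_j,\Gamma_j^*)\ge f_j-1-C/L.\end{equation}

Put $\delta=L^{-2/5}$. Since $1\le f_j\le CL^2$ and $J=\lfloor\sqrt L\rfloor$, there is $j\ge1$ with $f_j\ge(1-\delta)f_{j-1}$. We fix this $j$ and write
\[Z=Z_{j-1},\qquad Z'=Z_j,\qquad f=f_{j-1},\qquad r=r_j,\qquad m=m_j.\]

Make the change of position given by $M_{j-1}(Z)$. It does not affect $F(\Gamma_{j-1},\Gamma_{j-1}^*)$. It preserves \eqref{eq:T1}, and it preserves \eqref{eq:sep} and \eqref{eq:apriori} for two copies with the same value of $Z$. In the new position, write
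\[\E[V|Z]=(\bar T,\bar S),\qquad \bR=V-\E[V|Z]=(R,R^*),\qquad\bR'=V-\E[V|Z'],\]
and let $R'$ be the $T$-component of $\bR'$. Let $\bC=\E[\bR\bR^{\top}|Z]$ and $\bC'=\E[\bR'(\bR')^{\top}|Z']$, and let
\[\Gamma=\tfrac1N\E[RR^{\top}|Z],\qquad\Gamma^*=\tfrac1N\E[R^*(R^*)^{\top}|Z].\]
The matrix $M_{j-1}$ is admissible at level $j$, so $\E|\bR'|^2\ge2N(f_j-1)$. By the orthogonality of martingale increments,
\begin{equation}\label{eq:gap}\E|V|^2\le nL^C,\qquad\E|\bR|^2=2N(f-1),\qquad\E|\bR-\bR'|^2\le2N\delta f.\end{equation}

The change of position multiplies the bounds of Lemma \ref{lem:stable} by at most $L^3$. So we have the following two properties.
\begin{enumerate}
\item[(A)] Suppose that $\mathrm I(\omega;W|Z)\le q^3h^3$, and that $\mathcal A$ is an operator determined by $(Z,W)$ with $\|\mathcal A\|_{\op}\le1$. Then
\[\E\bigl|\E[\bR|Z,W]\bigr|^2\le nL^Ch^{-4},\qquad\bigl|\E\langle\mathcal A\bR,\bR\rangle-\E\tr(\mathcal A\bC)\bigr|\le nL^Ch^{-2}.\]
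The same holds for $Z',\bR',\bC'$ under the condition $\mathrm I(\omega;W|Z')\le q^3h^3r$.
\item[(B)] There are positive semidefinite decompositions $\bC=\bC_0+\bC_1$ and $\bC'=\bC_0'+\bC_1'$ with
\[\E\tr\bC_0,\ \E\tr\bC_0'\le\frac{nL^C}{h^4},\qquad\|\bC_1\|_{\op}\le\frac{L^C}{qh^3},\qquad\|\bC_1'\|_{\op}\le\frac{L^C}{qh^3r}.\]
\end{enumerate}

Let $\ell$ be uniform in $\mathcal L_j$, and define $y,z,z^\circ$ by \eqref{eq:yz}. The line, the signs and the indices are chosen independently of $(\omega,Z')$. By Lemma \ref{lem:good}(iii), every matrix $U$ determined by $(\omega,Z')$ satisfies
\begin{equation}\label{eq:frame}\E|Uy|^2,\ \ \E|Uz|^2,\ \ h\,\E|U(z-z^\circ)|^2\ \le\ \frac3N\,\E\|U\|_2^2.\end{equation}

View $\bC$ as an $N\times N$ array of blocks $C_{ii'}$ of size $2n\times2n$. The next lemma says that, on a typical line, only the average diagonal block matters.

\begin{lemma}\label{lem:block}
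{\rm(a)} Let $Q$ and $A$ be arbitrary random matrices of sizes $2n\times2n$ and $N\times N$. Assume that $\|Q\|_{\op}\le1$, that $\|A\|_{\op}\le9h/q$, and that $A$ is supported on $\ell\times\ell$ and has zero diagonal. Then $\E|\tr((Q\otimes A)\bC)|$ is negligible.

{\rm(b)} $\E\bigl\|\frac1q\sum_{i\in\ell}C_{ii}-\frac1N\sum_{i}C_{ii}\bigr\|_1$ is negligible.
\end{lemma}

\begin{proof}
Each point lies on $\ell$ with probability $1/q$. So $\bC_0$ contributes at most $9hN^{-1}\E\tr\bC_0$ to (a), and at most $2N^{-1}\E\tr\bC_0$ to (b). Both are negligible. For the other part we have
\[\E\|\bC_1\|_2^2\le\frac{L^C}{qh^3}\,\E\tr\bC\le qL^Ch^{-3}.\]

(a) Every off-diagonal block belongs to at most one line, and $\mathcal L_j$ has at least $q^2/L$ lines. Hence the off-diagonal blocks of $\bC_1$ on $\ell\times\ell$ have total expected squared Hilbert-Schmidt norm at most $L^C/(qh^3)$. Also $\|Q\otimes A\|_2^2\le2nq(9h/q)^2\le Cqh^2$. The Cauchy-Schwarz inequality gives the bound $L^Ch^{-1/2}$.

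(b) Vectors $x_i$ indexed by the plane, with $\sum_i x_i=0$, satisfy
\[\sum_{\text{all lines }\ell}\Bigl|\sum_{i\in\ell}x_i\Bigr|^2=(q+1)\sum_i|x_i|^2+\sum_{i\ne i'}\langle x_i,x_{i'}\rangle=q\sum_i|x_i|^2.\]
Apply this to the centered diagonal blocks of $\bC_1$. Their contribution to the matrix in (b) has expected squared Hilbert-Schmidt norm at most $L^C/(q^2h^3)$. We conclude by $\|\cdot\|_1\le\sqrt{2n}\,\|\cdot\|_2$.
\end{proof}

We now come to the main step.

\begin{proposition}\label{prop:gauss}
We have
\begin{equation}\E W_2^2\bigl(\Law(Ry\,|\,Z,\ell,y),\gamma_\Gamma\bigr)\le C\delta^{1/4}f,\qquad\E W_2^2\bigl(\Law(R^*z\,|\,Z,\ell,z),\gamma_{\Gamma^*}\bigr)\le C\delta^{1/4}f.\end{equation}
\end{proposition}

\begin{proof}
The two proofs are identical, so we give the first. Matrices acting on $\R^n$ are extended by zero to $\R^{2n}$ when needed. We write $\sum'$ for $\frac1m\sum_{b}\sum_{a\le m}$, where $b$ runs over the segments of $\ell$.

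\smallskip\noindent{\it Step 1: interpolation.} Let $\varphi\in\mathcal F$ depend on $(Z,\ell)$. Let $\zeta$ have law $\gamma_{I/(nL)}$, and put
\[\varphi_1(x)=\E_\zeta\varphi(x+\zeta),\qquad\varphi_2(x)=\E_\zeta\varphi_1(x+\zeta),\qquad Q=\nabla^2\varphi_2.\]
Then $0\le\varphi_2-\varphi\le1/L$ and $0\preceq Q\preceq I$. By Gaussian integration by parts, the derivative of $Q$ in a direction $d$ is $nL\,\E_\zeta[(\nabla^2\varphi_1(x+\zeta)d)\zeta^{\top}]$. Bessel's inequality therefore gives
\begin{equation}\label{eq:third}\|Q(x+d)-Q(x)\|_2^2\le nL|d|^2.\end{equation}

Put $w_b=\varepsilon_bRu_{b,a_b}$. For $0\le t\le1$ let
\[x_t=\sum_b\chi_bw_b+\sqrt{1-t}\,G,\]
where the $\chi_b$ are independent Bernoulli variables with mean $t$, and $G$ is $\Gamma^{1/2}$ applied to an independent standard Gaussian vector. Then $x_0=G$ and $x_1=Ry$.

The derivative of $\E\varphi_2(x_t)$ with respect to the mean of $\chi_b$ is the expected increment of $\varphi_2$ when a fresh copy of $w_b$ is added to $x_t-\chi_bw_b$. We average over the sign of this copy and use
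\[\tfrac12\bigl(\varphi_2(x+w)+\varphi_2(x-w)\bigr)-\varphi_2(x)=\tfrac12\int_{-1}^1(1-|s|)\langle Q(x+sw)w,w\rangle\,ds.\]
With $d_{b,a}=sRu_{b,a}-\chi_bw_b$, this gives, for $0<t<1$,
\begin{equation}\label{eq:deriv}
\frac{d}{dt}\E\varphi_2(x_t)=\frac12\int_{-1}^1(1-|s|)\,\E\Bigl[{\sum}'\bigl\langle Q(x_t+d_{b,a})Ru_{b,a},Ru_{b,a}\bigr\rangle-\tr\bigl(Q(x_t)\Gamma\bigr)\Bigr]ds.
\end{equation}
Fix $s$ and $t$, and write $x=x_t$. By \eqref{eq:gap} and \eqref{eq:frame},
\begin{equation}\label{eq:sizes}\E|x|^2\le Cf,\qquad\E{\sum}'|d_{b,a}|^2\le Cf.\end{equation}

\smallskip\noindent{\it Step 2: the shifts $d_{b,a}$ can be removed.} Let $H_{b,a}=Q(x+d_{b,a})-Q(x)$, so that $-I\preceq H_{b,a}\preceq I$. We claim that
\begin{equation}\label{eq:freeze}\Bigl|\E{\sum}'\langle H_{b,a}Ru_{b,a},Ru_{b,a}\rangle\Bigr|\le C\sqrt\delta\,f.\end{equation}
By \eqref{eq:gap}, \eqref{eq:frame} and the Cauchy-Schwarz inequality, replacing the two displayed occurrences of $R$ by $R'$ costs at most $C\sqrt\delta f$. We leave $H_{b,a}$ unchanged.

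To apply (A), choose a parallel class of $\mathcal L_j$ uniformly at random, and generate $x$ and the $d_{b,a}$ for each of its $q$ lines. Let $W$ consist of
\begin{itemize}
\item the class and all of its vectors $u_{b,a}$;
\item the vector $x+\zeta_\ell$, for each line $\ell$ of the class;
\item the vector $d_{b,a}+\zeta_{b,a}$, for each segment $b$ of these lines and each $a\le m$.
\end{itemize}
Here $\zeta_\ell$ and $\zeta_{b,a}$ are independent copies of $\zeta$. The class is independent of $(\omega,Z')$, and its vectors $u_{b,a}$ carry $mN$ bits. So \eqref{eq:channel} and \eqref{eq:sizes} give
\[\mathrm I(\omega;W|Z')\le mN+CnL\,qmf\le q^3h^3r.\]
Consider the operator
\[\mathcal A=\sum_{\ell\text{ in the class}}{\sum}'\bigl[\nabla^2\varphi(x+\zeta_\ell+d_{b,a}+\zeta_{b,a})-\nabla^2\varphi_1(x+\zeta_\ell)\bigr]\otimes u_{b,a}u_{b,a}^{\top}.\]
It is determined by $(Z',W)$. The lines of a class are disjoint, so Lemma \ref{lem:good}(ii) gives $\|\mathcal A\|_{\op}\le8h/q$. The average of the bracket over the noise is $H_{b,a}$. Applying (A) and dividing by $q$, we see that
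\[\E{\sum}'\langle H_{b,a}R'u_{b,a},R'u_{b,a}\rangle-\E{\sum}'\tr\bigl((H_{b,a}\otimes u_{b,a}u_{b,a}^{\top})\bC'\bigr)\]
is at most $L^C/h$ in absolute value.

In the last sum, $\bC_0'$ contributes at most $3N^{-1}\E\tr\bC'_0$ in absolute value, by Lemma \ref{lem:good}(iii). This is negligible. To treat $\bC'_1$, put $E_{b,a}=(I\otimes u_{b,a})^{\top}\bC_1'(I\otimes u_{b,a})$. Since $|u_{b,a}|^2\le2r/q$, property (B) gives $\|E_{b,a}\|_{\op}\le L^C/(q^2h^3)$. Also $\E\sum'\tr E_{b,a}\le Cf$. By \eqref{eq:third} and \eqref{eq:sizes},
\[\Bigl|\E{\sum}'\tr(H_{b,a}E_{b,a})\Bigr|^2\le\Bigl(\E{\sum}'\|H_{b,a}\|_2^2\Bigr)\Bigl(\E{\sum}'\|E_{b,a}\|_2^2\Bigr)\le CnLf\cdot\frac{L^Cf}{q^2h^3}.\]
This is negligible as well, and \eqref{eq:freeze} follows.

\smallskip\noindent{\it Step 3: the covariance.} After Step 2, the first term in \eqref{eq:deriv} has become
\[\E{\sum}'\langle Q(x)Ru_{b,a},Ru_{b,a}\rangle=\E\bigl\langle(Q(x)\otimes A_\ell)\bR,\bR\bigr\rangle.\]
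Now keep only the first two items in the definition of $W$. Then
\[\mathrm I(\omega;W|Z)\le mN+CnL\,qf\le q^3h^3.\]
So (A) applies at the level of $Z$, with $\mathcal A=\sum_\ell\nabla^2\varphi_1(x+\zeta_\ell)\otimes A_\ell$. It shows that the last expectation equals $\E\tr((Q(x)\otimes A_\ell)\bC)$ up to a negligible error. The diagonal entries of $A_\ell$ on $\ell$ are $1/q$. Hence, by Lemma \ref{lem:block}, this equals $\E\tr(Q(x)\Gamma)$ up to a negligible error.

We have shown that the derivative \eqref{eq:deriv} is at most $C\sqrt\delta f$ in absolute value. Therefore $|\E\varphi(Ry)-\E\varphi(G)|\le C\sqrt\delta f$, and Lemma \ref{lem:test} gives
\begin{equation}\label{eq:uncond}\E W_2^2\bigl(\Law(Ry\,|\,Z,\ell),\gamma_\Gamma\bigr)\le C\delta^{1/4}f.\end{equation}

\smallskip\noindent{\it Step 4: conditioning on $y$.} The decomposition in (B) induces $\Gamma=\Gamma^{(0)}+\Gamma^{(1)}$, where $\E\tr\Gamma^{(0)}$ is negligible and $\|\Gamma^{(1)}\|_{\op}\le L^C/(qh^3)$. By \eqref{eq:uncond}, we can construct vectors $G_0,G_1$ jointly with $(\omega,Z,\ell,y)$ so that
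\[\E|Ry-G_0-G_1|^2\le C\delta^{1/4}f\]
and, given $(Z,\ell)$, they are independent with laws $\gamma_{\Gamma^{(0)}}$ and $\gamma_{\Gamma^{(1)}}$. Given $\ell$, the vector $y$ takes at most $2^q$ values. So \eqref{eq:T2} gives
\[\E W_2^2\bigl(\Law(G_1|Z,\ell,y),\gamma_{\Gamma^{(1)}}\bigr)\le\frac{2L^C}{qh^3}\,\mathrm I(G_1;y\,|\,Z,\ell)\le\frac{2L^C}{h^3}.\]
Both $\E|G_0|^2$ and $\E W_2^2(\gamma_{\Gamma^{(1)}},\gamma_\Gamma)$ are at most $\E\tr\Gamma^{(0)}$. The triangle inequality completes the proof.
\end{proof}

\section{The lower bound for the radius}

We keep the notation of Section 5. We first check that $Z$ carries too little information to separate the laws of $y$ and $z$.

\begin{lemma}\label{lem:close}
There are couplings of $\Law(y|Z,\ell)$ and $\Law(z|Z,\ell)$ for which $1-\E\langle y,z\rangle$ is negligible.
\end{lemma}

\begin{proof}
Let $\nu_\ell$ be the uniform measure on the vectors with entries $\pm q^{-1/2}$ on $\ell$ and zero elsewhere. Fix the signs $\varepsilon_b$ and the indices $a_b$ on every line of $\mathcal L_j$. Shifting all indices cyclically modulo $m$ gives $m$ values of $y$ on each line. Under $P$, all these vectors are independent, and those on $\ell$ have law $\nu_\ell$.

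Apply the superadditivity of relative entropy, average over the signs and indices, and use convexity. Since $m=h^8r_{j-1}$, we get from \eqref{eq:info}
\[\E D\bigl(\Law(y|Z,\ell)\,\|\,\nu_\ell\bigr)\le\frac{q^3h^7r_{j-1}L^2}{m\,|\mathcal L_j|}\le\frac{qL^3}{h}.\]
The same holds for $z$. By Marton's inequality, we can couple both vectors to one vector with law $\nu_\ell$, so that the expected proportion of coordinates of $\ell$ in which $y$ and $z$ differ is negligible.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th:main}.} Recall that we assume \eqref{eq:assume} and must show that $\theta\ge1-CL^{-1/20}$.

Given $(Z,\ell)$, take any coupling of the conditional laws of $y$ and $z$. Given $(Z,\ell,y,z)$, take an optimal coupling $(G,G^*)$ of $\gamma_\Gamma$ and $\gamma_{\Gamma^*}$. Using Proposition \ref{prop:gauss}, glue to $G$ a configuration $\omega$ with law $\Law(\omega|Z,\ell,y)$. In the same way, glue to $G^*$ a pair $(\omega',z^\circ)$ with law $\Law((\omega,z^\circ)|Z,\ell,z)$.

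In what follows, $T$ and $R$ are evaluated at $(\omega,Z)$, while $S$ and $R^*$ are evaluated at $(\omega',Z)$. Each of $(Z,\ell,y,\omega)$ and $(Z,\ell,z,z^\circ,\omega')$ has its original law, and
\begin{equation}\label{eq:glued}\E|Ry-G|^2+\E|R^*z-G^*|^2\le C\delta^{1/4}f.\end{equation}
We estimate $\E\langle Ty,Sz\rangle$ from both sides.

\smallskip\noindent{\it Upper bound.} By \eqref{eq:sep}, \eqref{eq:apriori} and Lemma \ref{lem:good}(iv),
\[\E\langle Ty,Sz^\circ\rangle\le\theta+32n^{-2}L^2.\]
By \eqref{eq:gap} and \eqref{eq:frame}, the quantity $\E\bigl(|Ty|\,|S(z-z^\circ)|\bigr)$ is negligible. Hence
\begin{equation}\label{eq:upper}\E\langle Ty,Sz\rangle\le\theta+1/L.\end{equation}

\smallskip\noindent{\it Lower bound.} Expand
\[\langle Ty,Sz\rangle=\langle\bar Ty,\bar Sz\rangle+\langle Ry,\bar Sz\rangle+\langle\bar Ty,R^*z\rangle+\langle Ry,R^*z\rangle.\]
The two middle terms have negligible means. Indeed, by construction,
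\[\E\langle Ry,\bar Sz\rangle=\E\bigl\langle\E[Ry|Z,\ell,y],\bar Sz\bigr\rangle,\]
and $\E|\bar Sz|^2\le L^C$. On the original probability space, let $W$ consist of the parallel class of $\ell$ and all of its vectors $u_{b,a}$. Then $\mathrm I(\omega;W|Z)\le mN$. Given $(Z,W)$, the pair $(\ell,y)$ is independent of $\omega$. Jensen's inequality, Lemma \ref{lem:good}(ii) and (A) give
\[\E\bigl|\E[Ry|Z,\ell,y]\bigr|^2\le\E\bigl|\E[R|Z,W]\,y\bigr|^2\le\frac{8h}{q^2}\,\E\bigl\|\E[R|Z,W]\bigr\|_2^2\le L^Ch^{-3}.\]
The other middle term is treated in the same way.

By \eqref{eq:glued} and \eqref{eq:fid}, the last term satisfies
\[\E\langle Ry,R^*z\rangle\ge\E F(\Gamma,\Gamma^*)-C\delta^{1/8}f\ge f-1-C\delta^{1/8}f.\]
Together with \eqref{eq:upper}, this shows that for every coupling of $y$ and $z$,
\begin{equation}\label{eq:key}\theta\ge\E\langle\bar Ty,\bar Sz\rangle+f-1-C\delta^{1/8}f.\end{equation}

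\smallskip\noindent{\it Two choices of the coupling.} First let $y$ and $z$ be independent given $(Z,\ell)$. Their conditional laws are symmetric, so $\E\langle\bar Ty,\bar Sz\rangle=0$. Since $\theta\le1$, \eqref{eq:key} gives $f\le3$.

Next use the coupling of Lemma \ref{lem:close}. Let $\Theta=\E[R^{\top}R^*|Z]$, computed on the original probability space, where both factors are evaluated at the same configuration. By \eqref{eq:T1}, $\bar T^{\top}\bar S=I-\Theta$. Thus
\[\E\langle\bar Ty,\bar Sz\rangle=\E\langle y,z\rangle-\E\sum_{i\in\ell}\Theta_{ii}y_iz_i-\E\sum_{\substack{i,i'\in\ell\\ i\ne i'}}\Theta_{ii'}y_iz_{i'}.\]
Since $|y_iz_i|=1/q$ on $\ell$, the diagonal term is at most
\[\frac1N\,\E\sum_i|\Theta_{ii}|\le\frac1{2N}\,\E|\bR|^2=f-1.\]
For the off-diagonal term, Lemma \ref{lem:good}(ii) and the Cauchy-Schwarz inequality show that $\E[yz^{\top}|Z,\ell]$ has operator norm at most $8h/q$. Its off-diagonal part $A$ therefore has norm at most $9h/q$. The term in question equals $\E\tr((Q\otimes A)\bC)$ with $Q=\left(\begin{smallmatrix}0&I\\0&0\end{smallmatrix}\right)$, and it is negligible by Lemma \ref{lem:block}(a).

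Consequently $\E\langle\bar Ty,\bar Sz\rangle\ge1-(f-1)-1/L$. Inserting this in \eqref{eq:key} and using $f\le3$, we get
\[\theta\ge1-C\delta^{1/8}=1-CL^{-1/20},\]
as required. \hfill$\Box$

\begin{thebibliography}{99}
\footnotesize

\bibitem{ACHKN} S.\ Aaronson, X.\ Chen, E.\ Hazan, S.\ Kale and A.\ Nayak, {\sl Online learning of quantum states}, Advances in Neural Information Processing Systems {\bf 31} (2018).

\bibitem{AFKS} N.\ Alon, E.\ Fischer, M.\ Krivelevich and M.\ Szegedy, {\sl Efficient testing of large graphs}, Combinatorica {\bf 20} (2000), 451--476.

\bibitem{BJL} R.\ Bhatia, T.\ Jain and Y.\ Lim, {\sl On the Bures-Wasserstein distance between positive definite matrices}, Expo. Math. {\bf 37} (2019), 165--191.

\bibitem{BS} J.\ Bourgain and S.\ J.\ Szarek, {\sl The Banach-Mazur distance to the cube and the Dvoretzky-Rogers factorization}, Israel J. Math. {\bf 62} (1988), 169--180.

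\bibitem{Carlen} E.\ Carlen, {\sl Trace inequalities and quantum entropy: an introductory course}, Contemp. Math. {\bf 529} (2010), 73--140.

\bibitem{CT} T.\ M.\ Cover and J.\ A.\ Thomas, {\sl Elements of Information Theory}, Second edition, Wiley (2006).

\bibitem{FMT} M.\ Fickus, D.\ G.\ Mixon and J.\ C.\ Tremain, {\sl Steiner equiangular tight frames}, Linear Algebra Appl. {\bf 436} (2012), 1014--1027.

\bibitem{Gluskin} E.\ D.\ Gluskin, {\sl Diameter of the Minkowski compactum is approximately equal to $n$}, Funct. Anal. Appl. {\bf 15} (1981), 57--58.

\bibitem{John} F.\ John, {\sl Extremum problems with inequalities as subsidiary conditions}, Studies and Essays Presented to R.\ Courant, Interscience, New York (1948), 187--204.

\bibitem{LS} M.\ Lassak and S.\ J.\ Szarek, {\sl Banach-Mazur distance and related methods of comparing convex bodies}, Preprint (2026), arXiv:2611.21947.

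\bibitem{Marton} K.\ Marton, {\sl A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory {\bf 32} (1986), 445--446.

\bibitem{Reeves} G.\ Reeves, {\sl Conditional central limit theorems for Gaussian projections}, Proc. IEEE International Symposium on Information Theory (2017).

\bibitem{Stromquist} W.\ Stromquist, {\sl The maximum distance between two-dimensional Banach spaces}, Math. Scand. {\bf 48} (1981), 205--225.

\bibitem{Talagrand} M.\ Talagrand, {\sl Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. {\bf 6} (1996), 587--600.

\bibitem{Tao} T.\ Tao, {\sl Szemer\'edi's regularity lemma revisited}, Contrib. Discrete Math. {\bf 1} (2006), 8--28.

\bibitem{Tropp} J.\ A.\ Tropp, {\sl User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. {\bf 12} (2012), 389--434.

\bibitem{Vershynin} R.\ Vershynin, {\sl Introduction to the non-asymptotic analysis of random matrices}, Compressed Sensing, Cambridge University Press (2012), 210--268.

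\bibitem{Villani} C.\ Villani, {\sl Topics in Optimal Transportation}, Graduate Studies in Mathematics {\bf 58}, Amer. Math. Society (2003).

\bibitem{WB} P.\ Wocjan and T.\ Beth, {\sl New construction of mutually unbiased bases in square dimensions}, Quantum Inf. Comput. {\bf 5} (2005), 93--101.

\end{thebibliography}

\noindent{\bf Keywords:} Banach-Mazur distance; Banach-Mazur compactum; Random normed spaces; Relative entropy; Gaussian approximation.

\smallskip

\noindent{\bf 2020 MSC:} Primary 46B20; Secondary 46B06, 52A21, 52A23.

\end{document}
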